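\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\one}{\mathbf 1}
\newcommand{\bG}{\bm G}
\newcommand{\bB}{\bm B}
\newcommand{\bg}{\bm g}
\newcommand{\bx}{\bm x}
\newcommand{\by}{\bm y}
\newcommand{\bw}{\bm w}
\newcommand{\bsg}{\bm\sigma}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cX}{\mathcal X}
\newcommand{\Ent}{\mathsf H}
\newcommand{\sq}{\mathsf q}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ksat}{\kappa_{\rm SAT}}
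\newcommand{\kener}{\tilde\kappa_{\rm ener}}
\newcommand{\kentr}{\tilde\kappa_{\rm entr}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\title{The Local Entropy of the Symmetric Binary Perceptron\\ at Every Density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We count the solutions of the symmetric binary perceptron at margin $\kappa$ that lie at a given Hamming distance from a typical solution at margin $\kappa_0$. Barbier, El Alaoui, Krzakala and Zdeborov\'a approximated this local entropy as the constraint density $\alpha$ tends to zero, under an unproved concentration assumption. We compute it exactly and unconditionally, for every $\alpha$, every $\kappa_0$ above the satisfiability threshold, every $\kappa$ and every distance. The answer is a Parisi-type variational formula. It has two consequences at small density: i) it reduces to the replica symmetric prediction in an explicit region; ii) it agrees with the annealed entropy up to $o(\alpha)$ in the window $\kappa\asymp\sqrt{\alpha/\log(1/\alpha)}$. This proves the predicted energetic threshold $1.239$, and shows that the limiting entropy profile becomes monotone at $1.429$.
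\end{abstract}

\section{Introduction}
\subsection{Background and Motivation}
Let $\bG$ be an $M\times N$ matrix of independent standard Gaussians, with rows $\bg_a$ and $M=\lfloor\alpha N\rfloor$. The solution set of the symmetric binary perceptron (SBP) at margin $\kappa$ is
\[
S(\bG,\kappa)=\{\bx\in\{-1,1\}^N:\ \|\bG\bx\|_\infty\le\kappa\sqrt N\}.
\]
Throughout, $z$ and $z'$ are independent standard Gaussians. The satisfiability threshold $\ksat(\alpha)$ solves $\P(|z|\le\kappa)^\alpha=1/2$. Above it almost all solutions are isolated \cite{APZ,PX,ALS}, and yet efficient algorithms find solutions when $\alpha$ is small \cite{ALS2,GKPX}. The local entropy, which counts the solutions at a given distance from a reference point, was proposed as a way to see the rare dense regions that these algorithms reach \cite{Bal,BDLZ}.

Barbier, El Alaoui, Krzakala and Zdeborov\'a \cite{BEKZ} take as reference a uniform element of $S(\bG,\kappa_0)$. Their main theorem says that the local entropy and an annealed expression $\phi_1$ have vanishing difference as $\alpha,\kappa\to0$ with $\alpha\log(1/\kappa)\to0$. Three issues remain. The theorem assumes exponential concentration of a truncated log-partition function. It gives no formula at a fixed $\alpha$, for which \cite{BEKZ} offers a replica prediction. Finally, its error is not small compared with $\alpha$, which is the size of the entropy in the window $\kappa\asymp\sqrt{\alpha/\log(1/\alpha)}$. The two thresholds found in that window were therefore derived heuristically.

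Perceptron free energies are now much better understood. Variational formulas on the whole cube hold at every density for bounded potentials \cite{OAI}, and for random Lipschitz potentials by work of Fu and Sohn \cite{FS}; see the account in \cite{CM}. Boursier and Mourrat \cite{BM} treat multi-species spin glasses with Gaussian Hamiltonians at fixed magnetization. These are positive temperature results, and \cite{OAI} points out that hard constraints need further control of the order of limits. For hard constraints on the whole cube, the replica symmetric formula is known at small density \cite{Tal,BNSX}, and weaker concentration estimates are in \cite{NS}. The local entropy involves hard constraints with random centres on a slice of the cube, and none of these results determines it.

\subsection{Summary of our results}
\paragraph{An exact formula:} Theorem~\ref{thm:main} identifies the limit of the local entropy over the whole parameter range. It needs no assumption and no truncation of the logarithm. In the planted model it comes with exponential concentration.

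\paragraph{Small densities and thresholds:} Theorem~\ref{thm:small} bounds the gap between the formula and $\phi_1$. The gap is negligible compared with the constraint term of $\phi_1$ whenever that term is small, uniformly in the distance and the margins. The theorem also gives a criterion for replica symmetry, which covers the regime of the main theorem of \cite{BEKZ}. Corollary~\ref{cor:thr} treats the two thresholds.

\paragraph{Methods:} We first solve a model with soft constraints on a slice. This part follows the plan of \cite{OAI}: Mourrat's contact point argument \cite{Mou} for the upper bound, and the Aizenman--Sims--Starr scheme \cite{ASS} with two added patterns for the lower bound. The concavity needed at fixed magnetization is due to \cite{BM}. We handle the slice in the cavity step by an exact penalty. We then turn approximate solutions into exact ones using a few reserved coordinates, an idea that goes back to Kim and Roche \cite{KR} (see also \cite{DS}). Our version is a uniform statement proved by duality and partial colouring. A continuity argument shows that it costs no entropy.

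\subsection{Organization of the paper and the level of rigour}
Section~\ref{sec:def} states the results and Section~\ref{sec:pl} reduces them to the planted model. Section~\ref{sec:fun} studies the variational functionals. Sections~\ref{sec:soft} and~\ref{sec:hard} treat soft and hard constraints, and Section~\ref{sec:an} analyses the formula. All arguments are rigorous, and the external results are stated where they are used. Decimal values are quoted from \cite{BEKZ} and play no role in the proofs. Section~\ref{sec:con} lists what we do not prove.

\section{Definitions and main theorem}\label{sec:def}
Fix $\alpha,\kappa>0$, $\kappa_0>\ksat(\alpha)$ and $r\in(0,1)$, and put $m=1-2r$. Let $r_N\to r$ with $Nr_N$ an integer. Under $\P_{\rm rd}$, the matrix $\bG$ is conditioned on $S(\bG,\kappa_0)\ne\emptyset$ and $\bx_0$ is uniform in that set. As in \cite{BEKZ}, define
\[
Z_N=\big|\{\bx\in S(\bG,\kappa):d_H(\bx,\bx_0)=Nr_N\}\big|,\qquad
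\phi_{N,\delta}=\tfrac1N\E_{\rm rd}\max\{\log Z_N,N\delta\}.
\]
Let $w$ be a standard Gaussian conditioned on $|w|\le\kappa_0$, and let $\Ent(r)=-r\log r-(1-r)\log(1-r)$. The annealed local entropy is
\[
\phi_1=\Ent(r)-\alpha I,\qquad I=-\E\log\P\big(|mw+\sqrt{1-m^2}\,z|\le\kappa\,\big|\,w\big).
\]

A \emph{path} is a nondecreasing step function $p:[0,1)\to[0,\infty)$. We write $p_j$ for its value on $[\zeta_j,\zeta_{j+1})$, where $0=\zeta_0<\dots<\zeta_{k+1}=1$. Given a function $f$ and $D\ge p_k$, set $p_{-1}=0$, $p_{k+1}=D$, $\Phi_{k+1}=f$ and
\begin{equation}\label{eq:rec}
\Phi_{j-1}(y)=\frac1{\zeta_j}\log\E\exp\zeta_j\Phi_j\big(y+\sqrt{p_j-p_{j-1}}\,z\big),\qquad \cF(f,D;p)=\Phi_{-1}(0).
\end{equation}
The step $j=0$ is a plain expectation. Refining the grid does not change $\cF$.

The centred spin takes the values $\sigma_\pm=(\pm1-m)/\sqrt{1-m^2}$. Both satisfy $\sigma^2=1+c_m\sigma$, with $c_m=-2m/\sqrt{1-m^2}$. Let $\theta_b(y)=\log\sum_{\sigma=\sigma_\pm}e^{\sigma(y+b)}$ and
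\[
\ell(h)=\min_{b\in\R}\cF(\theta_b,D;h)-\frac D2,\qquad \cS(q)=\sup_{\text{paths }h}\Big\{\ell(h)+\frac12\int_0^1hq\Big\}.
\]
Increasing $D$ by $t$ replaces $\theta_b$ by $\theta_{b+c_mt/2}+t/2$, so $\ell$ does not depend on $D$. For a potential $f(w,y)$ put $V_f(q)=\E_w\cF(f(w,\cdot),1;q)$. We write $V_\kappa$ when $f=\log\one\{|mw+\sqrt{1-m^2}\,y|\le\kappa\}$. Finally,
\begin{equation}\label{eq:P}
\cP=\cP(\alpha,\kappa)=\inf_q\{\cS(q)+\alpha V_\kappa(q)\}\in[-\infty,\infty),
\end{equation}
where $q$ ranges over paths with values in $[0,1)$. We write $t_+=\max\{t,0\}$.

\begin{theorem}\label{thm:main}
For all $\alpha,\kappa>0$, $\kappa_0>\ksat(\alpha)$ and $r\in(0,1)$,
\[
\tfrac1N\log\max\{Z_N,1\}\longrightarrow\cP_+\quad\text{in $\P_{\rm rd}$-probability}.
\]
In particular $\phi_{N,\delta}\to\max\{\cP,\delta\}$ for every $\delta\ge0$. If $\cP<0$, then $Z_N=0$ with high probability.
\end{theorem}

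Let $J=J(r)=e^{-z_r^2}/(4\pi r(1-r))$, where $\P(z\le z_r)=r$. The Gaussian tail expansion gives
\begin{equation}\label{eq:J}
J(r)=r\big(\log\tfrac1r-\tfrac12\log\log\tfrac1r+O(1)\big)\qquad(r\to0).
\end{equation}
Both $J$ and $\Ent$ are symmetric about $1/2$, so $\Ent/J$ is bounded on $(0,1)$ and tends to $1$ at the endpoints.

\begin{theorem}\label{thm:small}
Put $\eps=\alpha I$.
\begin{enumerate}
\item[(a)] Always $\cP\le\phi_1$. If $\eps\le J$, then $\cP\ge\Ent(r)(1-\eps/J)$.
\item[(b)] There is an absolute constant $C$ such that, whenever $\eps\le1/100$,
\[
0\le(\phi_1)_+-\cP_+\le C\min\Big\{\frac{\eps^2}{r(1-r)},\ \eps\,\frac{\log\log(1/\eps)}{\log(1/\eps)}\Big\}.
\]
\item[(c)] If $\rho=\sqrt{\alpha r(1-r)}\le1/2$ and $\cP>\Ent(\rho)$, then
\begin{align*}
\cP=\inf_{0\le q<1}\sup_{h\ge0}\min_b\Big\{&\E\,\theta_b(\sqrt h\,z)-\tfrac h2(1-q)\\
&+\alpha\E\log\P\big(|mw+\sqrt{1-m^2}(\sqrt q\,z+\sqrt{1-q}\,z')|\le\kappa\,\big|\,w,z\big)\Big\}.
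\end{align*}
\end{enumerate}
\end{theorem}

\begin{remark}
In the regime of \cite[Theorem 1]{BEKZ}, $r$ is fixed and $\eps=O(\alpha\log(1/\kappa))\to0$. Part (b) gives that theorem without its assumption and with error $O(\eps^2)$. Part (c) applies for small $\alpha$ and gives the exact value. Its functional is the replica symmetric one of \cite[Appendix A]{BEKZ}, where the overlap is $m^2+(1-m^2)q$.
\end{remark}

Let $E(s)=-\log\P(\sqrt s\,|z|\le1)$ for $s>0$, and
\[
\kener=2\sqrt{\sup_sE(s)/s}\approx1.239,\qquad \kentr=2\sqrt{\sup_sE'(s)}\approx1.429.
\]

\begin{corollary}\label{cor:thr}
Let $\alpha\to0$ and $\upsilon=\alpha/\log(1/\alpha)$. Suppose that $\kappa=\tilde\kappa\sqrt\upsilon$ with $\tilde\kappa>0$, and that $\kappa_0/\sqrt\upsilon\to\tilde\kappa_0<\infty$. At $r=\tilde r\upsilon/4$ we have $\cP_+/\alpha\to\tilde\phi(\tilde r)_+$, where, with $U$ uniform on $[-1,1]$,
\[
\tilde\phi(\tilde r)=\frac{\tilde r}4+\E\log\P\big(|\tilde\kappa_0U+\sqrt{\tilde r}\,z|\le\tilde\kappa\,\big|\,U\big).
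\]
If $\tilde\kappa_0=0$, the following hold for all small $\alpha$.
\begin{enumerate}
\item[(a)] If $\tilde\kappa>\kener$, then $\cP>0$ for every $r\in(0,1)$. If $\tilde\kappa<\kener$, then $\cP<0$ on an interval of distances.
\item[(b)] If $\tilde\kappa<\kentr$, then $\cP_+$ is not monotone in $r\in(0,1/2)$. If $\tilde\kappa>\kentr$, the limit profile $\tilde\phi$ is positive and strictly increasing.
\end{enumerate}
\end{corollary}

The rescaled formula in \cite{BEKZ} has a truncated Gaussian in place of $\tilde\kappa_0U$. The two agree when $\tilde\kappa_0=0$.

\section{The planted model and contiguity}\label{sec:pl}
Under the planted law $\P_{\rm pl}$, the vector $\bx_0$ is uniform on the cube and $\bG$ is conditioned on $\bx_0\in S(\bG,\kappa_0)$. By symmetry take $\bx_0=\one$. Let $\Sigma_K$ be the set of points of the cube with $K$ minus signs, and let $m_N=1-2r_N$. Splitting each row into its components along and orthogonal to $\one$ gives
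\begin{equation}\label{eq:Zpl}
Z_N\overset{d}=\big|\{\bx\in\Sigma_{Nr_N}:\ \|m_N\bw+\bG(\bx-m_N\one)/\sqrt N\|_\infty\le\kappa\}\big|.
\end{equation}
On the right, $\bG$ is standard Gaussian and $\bw$ is an independent vector of i.i.d.\ copies of $w$. We call an event \emph{overwhelming} if it fails with probability at most $e^{-cN}$, for some $c>0$ and all large $N$.

\begin{theorem}\label{thm:pl}
Under $\P_{\rm pl}$, the event $Z_N\le e^{N\mu}$ is overwhelming for every real $\mu>\cP$, and the event $Z_N\ge e^{N\mu}$ is overwhelming whenever $0<\mu<\cP$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main} from Theorem~\ref{thm:pl}]
Write $S=S(\bG,\kappa_0)$. For $\kappa_0>\ksat$ it is known that $N^{-1}\log(|S|/\E|S|)\to0$ in probability. This is proved in \cite{PX} under a numerical hypothesis that was removed in \cite{ALS}; the unconditional Gaussian statement is recorded in \cite[Section 3]{Alt}. We have $d\P_{\rm pl}/d\P_{\rm rd}=\P(S\ne\emptyset)|S|/\E|S|$. So, as in \cite{PX,BEKZ}, if $\P_{\rm pl}(A)\le e^{-cN}$ then
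\[
\P_{\rm rd}(A)\le\P_{\rm rd}\big(|S|<e^{-cN/2}\E|S|\big)+2e^{-cN/2}\to0 .
\]
This gives convergence in probability, and also the last claim by taking $\cP<\mu<0$. The expectations converge because $Z_N\le2^N$.
\end{proof}

\section{The variational functionals}\label{sec:fun}
Let $f$ be smooth, with bounded derivatives of every positive order. Put $\zeta(s)=\zeta_j$ on $[p_{j-1},p_j)$ and $\Delta_j=\zeta_{j+1}-\zeta_j$. The recursion \eqref{eq:rec} solves
\[
\partial_s\Phi+\tfrac12(\Phi_{yy}+\zeta\Phi_y^2)=0,\qquad\Phi(D,\cdot)=f,
\]
and $\cF=\Phi(0,0)$. Let $dY=\zeta\Phi_y\,ds+dW$ with $Y_0=0$, and let $\cL=\partial_s+\frac12\partial_y^2+\zeta\Phi_y\partial_y$. Differentiating the equation gives $\cL\Phi_y=0$ and $\cL\Phi_{yy}=-\zeta\Phi_{yy}^2$. Hence $\Phi_y(s,Y_s)$ is a martingale, and
\begin{equation}\label{eq:second}
\Phi_{yy}(s,Y_s)=\E\Big[f''(Y_D)+\int_s^D\zeta\,\Phi_{yy}^2\,\Big|\,Y_s\Big]\in\big[\inf f'',\ \|f''\|_\infty+\|f'\|_\infty^2\big].
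\end{equation}
Define $\Gamma(s)=\E\Phi_y(s,Y_s)^2$. Since $\Gamma'=\E\Phi_{yy}^2$, this function is nondecreasing, bounded and Lipschitz, uniformly in the path. Raising $p_j$ lowers $\zeta$ by $\Delta_j$ on a short interval, so linearizing the equation gives
\begin{equation}\label{eq:grad}
\partial_{p_j}\cF=-\tfrac12\Delta_j\Gamma(p_j).
\end{equation}
This holds one-sidedly at the boundary of the cone of paths. Write $\bar p=\int p$ and $\Var(p)=\int(p-\bar p)^2$.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item[(a)] $|\cF(p')-\cF(p)|\le\frac12\|f'\|_\infty^2\|p'-p\|_{L^1}$.
\item[(b)] If $\int_u^1p'\ge\int_u^1p$ for all $u$, then $\cF(p')\le\cF(p)$.
\item[(c)] If $\Gamma'\le\Lambda$ on $[0,p_k]$ for all paths between $\bar p$ and $p$, then $\cF(p)\ge\cF(\bar p)-\frac\Lambda4\Var(p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $p^t=p+t(p'-p)$, with associated function $\Gamma^t$. By \eqref{eq:grad},
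\[
\cF(p')-\cF(p)=-\frac12\int_0^1\!\!\int_0^1\Gamma^t(p^t(u))\,(p'-p)(u)\,du\,dt .
\]
This gives (a). Since $\Gamma^t\circ p^t$ is nonnegative and nondecreasing, summation by parts gives (b). On the segment from $\bar p$ to $p$ the inner integral is a covariance, at most $\Lambda t\Var(p)$. This gives (c).
\end{proof}
By (a), $V_f$ extends to all nondecreasing functions with values in $[0,1]$, and (b) remains true for them.

Now take $f=\theta_b$. The drift of $Y$ is bounded, so $\partial_b^2\cF\ge\E\theta_b''(Y_D)$ is bounded below for $b$ in compact sets, uniformly in $h\le D$. Thus there is a unique minimizer $b(h)$, and it is bounded for $h\le D$. We compute $\Gamma$ at $b(h)$ and set $\sq_h=\Gamma\circ h$. By the envelope theorem, \eqref{eq:grad} and Lemma~\ref{lem:order} hold for $\ell$.

Given $Y$, draw $\sigma$ with probability proportional to $e^{\sigma(Y_D+b)}$. Then $\Phi_y(s,Y_s)=\E[\sigma|Y_s]$. At $b(h)$ the spin has mean $0$, hence variance $1$. By \eqref{eq:second}, $0<\Phi_{yy}\le\Var(\sigma|Y_s)$. The right side is at most $1/(1-m^2)$ and has mean at most $1$. Therefore
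\begin{equation}\label{eq:spin}
\sq_h<1,\qquad\Gamma(0)=0,\qquad\Gamma'\le1/(1-m^2).
\end{equation}
Also $\ell$ is nonincreasing and $\ell(0)=\Ent(r)$, so $\min\cS=\cS(0)=\Ent(r)$.

The next lemma is due to Boursier and Mourrat \cite{BM}, in a different normalization. We include a short proof, which uses the sign criterion of Chen, Issa and Mourrat \cite{CIM}.

\begin{lemma}\label{lem:concave}
The functional $\ell$ is concave. Consequently $\cS(\sq_h)=\ell(h)+\frac12\int h\sq_h$ for every path $h$.
\end{lemma}
\begin{proof}
By continuity, fix a grid and assume $0<h_0<\dots<h_k<D$. For $s\le h_j$ put
\[
v=\Phi_{yy},\qquad G^j(s,y)=\E[\Phi_y(h_j,Y_{h_j})^2\mid Y_s=y],\qquad\psi^j=G^j_y/v.
\]
Both $v$ and $G^j_y$ solve $\cL F=-\zeta vF$, and $\psi^j(h_j,\cdot)=2\Phi_y(h_j,\cdot)$. By the Feynman--Kac formula,
\[
\psi^j(s,y)=\tilde\E[2\Phi_y(h_j,Y_{h_j})\mid Y_s=y].
\]
Here $\tilde\P$ is the Doob transform with bounded density $v(h_j,Y_{h_j})e^{\int\zeta v}/v(s,y)$. Under it, $Y$ is a nonexploding diffusion with the additional smooth drift $v_y/v$. One-dimensional diffusions preserve the order of their starting points, and $\Phi_y$ is bounded and increasing. So $\psi^j$ is bounded and $\psi^j_y\ge0$.

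We have $\partial_{h_i}\Phi(s,\cdot)=-\frac12\Delta_iG^i(s,\cdot)$ for $s<h_i$. Let $i<j$. Moving $h_i$ affects $G^j$ only through the drift $\zeta\Phi_y$, so
\[
\partial_{h_i}G^j(0,0)=-\Delta_i\E[\Phi_yG^j_y](h_i,Y_{h_i})-\frac{\Delta_i}2\int_0^{h_i}\zeta\,\E[G^i_yG^j_y]\,ds.
\]
The minimization over $b$ subtracts $\cF_{h_ib}\cF_{h_jb}/\cF_{bb}$ from the Hessian. Hence
\[
\frac{4\,\partial_{h_i}\partial_{h_j}\ell}{\Delta_i\Delta_j}=\E[v\psi^i\psi^j](h_i,Y_{h_i})+\int_0^{h_i}\zeta\,\E[v^2\psi^i\psi^j]\,ds-(v\psi^i\psi^j)(0,0).
\]
From $v\cL\psi^j+v_y\psi^j_y=0$ we get $\cL(v\psi^i\psi^j)+\zeta v^2\psi^i\psi^j=v\psi^i_y\psi^j_y\ge0$. A bounded local submartingale is a submartingale, so the right side is nonnegative.

Next add $t$ to $D$ and to all the $h_i$. This prepends an interval on which $\zeta=0$. The value $\Gamma(h_j)$ becomes $\E G^j(0,\sqrt t\,z+\beta_t)$, where $\E\Phi_y(0,\sqrt t\,z+\beta_t)=0$. Its derivative at $t=0$ is $\frac12(G^j_{yy}-G^j_yv_y/v)=\frac12v\psi^j_y\ge0$.

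The Hessian $(\ell_{ij})$ thus has nonnegative off-diagonal entries and nonpositive row sums. For every vector $\xi$,
\[
\sum_{i,j}\ell_{ij}\xi_i\xi_j=\sum_i\xi_i^2\sum_j\ell_{ij}-\sum_{i<j}\ell_{ij}(\xi_i-\xi_j)^2\le0.
\]
The last claim follows because the gradient of $\ell$ at $h$ is $-\sq_h/2$.
\end{proof}

\section{Soft constraints in the planted model}\label{sec:soft}
In this section $f(w,y)$ is bounded and continuous. It is smooth in $y$, and its $y$-derivatives $f',f'',\dots$ are continuous with compact support. For any $\bx$ in the cube let
\[
\bsg=\frac{\bx-m\one}{\sqrt{1-m^2}},\qquad T=\sum_i\sigma_i,\qquad S_a=\frac{\bg_a\cdot\bsg}{\sqrt N},\qquad H(\bx)=\sum_{a\le M}f(w_a,S_a).
\]
Put $Z^f_K=\sum_{\bx\in\Sigma_K}e^{H(\bx)}$, $K_*=\lfloor rN\rfloor$ and $Z^f=Z^f_{K_*}$. Replicas have overlaps $R_{ll'}=\bsg^l\cdot\bsg^{l'}/N$, and $R_{11}=1+c_mT/N$. On $\Sigma_{K_*}$ we have $T=O(1)$.

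\begin{proposition}\label{prop:soft}
If $M/N\to\alpha$, then
\[
\tfrac1N\E\log Z^f\longrightarrow\cP_f:=\inf_q\{\cS(q)+\alpha V_f(q)\}.
\]
If $f\le0$, $0<\rho\le1/2$ and $\Ent(\rho)<\cP_f$, the infimum can be restricted to $q\le1-\rho/(2r(1-r))$.
\end{proposition}

Since $f$ is bounded, we may prove this with $M$ a Poisson variable of mean $\alpha N$.

\begin{lemma}\label{lem:slice}
If $M\le C_0N$ and $\|\bG\|_{\rm op}\le C_0\sqrt N$, then $Z^f_K\le e^{C|K-K_*|}Z^f$ for all $K$, with $C$ independent of $N$. For large $C_0$ this event is overwhelming.
\end{lemma}
\begin{proof}
Let $K<K_*$ and $\bx\in\Sigma_K$. Flip a plus sign at $i$ to obtain $\bx^i$. By Taylor's formula,
\[
H(\bx^i)-H(\bx)\ge-\frac{\sigma_+-\sigma_-}{\sqrt N}\sum_af'(w_a,S_a)g_{ai}-\frac CN\sum_ag_{ai}^2.
\]
By the operator norm bound, the average of the right side over the $N-K\ge(1-r)N$ choices of $i$ is at least $-C$. Jensen's inequality gives $(K+1)Z^f_{K+1}\ge(N-K)e^{-C}Z^f_K$. Now iterate. The case $K>K_*$ is symmetric.
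\end{proof}

\subsection{Standard tools}
We use the following facts from \cite[Chapters 1--4]{Pan} and \cite{PT}. Brackets denote Gibbs averages. Let $X_d$, $d\ge1$, be independent centred Gaussian fields with covariance $(R_{12}/\max\sigma_\pm^2)^d$. Put
\[
\cX_u=s_N\sum_{d\ge1}2^{-d}u_dX_d,\qquad s_N=N^{1/3}.
\]
For bounded $u$, overwhelmingly $\max_{\bx}|\cX_u|\le N^{0.9}$.

\medskip\noindent\textbf{(T1) Cascades.} Let $(\nu_\gamma)_{\gamma\in\mathbb N^k}$ be the Ruelle cascade for the grid $(\zeta_j)$, and let $\gamma\wedge\gamma'$ be the depth of the common ancestor. Tilt the cascade by an integrable function of independent marks on the tree, identically distributed at each depth. Two replicas then have $\gamma^1\wedge\gamma^2=j$ with averaged probability $\Delta_j$. The log-partition function is within $O(1)$ in $L^1$ of its conditional mean given the root mark.

In particular, take independent Gaussian fields $y^i(\gamma)$ with covariances $p^i_{\gamma\wedge\gamma'}$. Complete each to variance $D_i$ by a Gaussian that is integrated inside the Gibbs average, and tilt by $\exp\sum_if_i(y^i)$. The mean log-partition function is $\sum_i\cF(f_i,D_i;p^i)$. Given $\gamma^1\wedge\gamma^2=j$, the pairs of values of $y^i$ at the two replicas are independent over $i$. Each pair is distributed as the endpoints of two copies of $Y$ that coincide until time $p^i_j$ and then run independently.

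\medskip\noindent\textbf{(T2) Overlaps.} Suppose the Hamiltonian contains $\cX_u$ with $1\le u_d\le2$, that $R_{11}\to1$ in probability, and that $\E\la|X_d-\E\la X_d\ra|\ra=o(s_N)$ for each $d$. Then every subsequential limit of the overlap array satisfies the Ghirlanda--Guerra identities. In such a limit $R_{12}\in[0,1]$. If $q$ is its quantile function and paths $q^k\le1$ converge to $q$, the array is the limit in law of the cascade arrays $(q^k_{\gamma^l\wedge\gamma^{l'}})$ with diagonal $1$.

\medskip\noindent\textbf{(T3) Continuity.} Tilt a random probability measure by functions, of at most linear growth, of fresh Gaussian fields with bounded covariance kernels and of bounded observables. The mean log-normalization and the mean tilted averages of bounded continuous functions depend continuously on the joint law of the replica arrays of these kernels and observables.

\medskip\noindent\textbf{(T4) Fluctuations.} Suppose the Hamiltonian contains $uX$, and the log-partition function is within $C\sqrt N$ in $L^1$ of its mean $\vartheta$ on $[u-y,u+y]$. Then convexity gives
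\[
\E\la|X-\E\la X\ra|\ra\le\sqrt{\vartheta''(u)}+\vartheta'(u+y)-\vartheta'(u-y)+4C\sqrt N/y.
\]
The hypothesis holds in all the models below, by (T1), bounded differences in the patterns and Gaussian concentration.

\subsection{The upper bound}
Fix a path $q<1$ with grid $(\zeta_j)$, and fix $\eps>0$. Let $H_t$ have a Poisson$(tN)$ number of patterns. For $h$ on the same grid, let $\by_h(\gamma)\in\R^N$ have independent coordinates with covariance $h_{\gamma\wedge\gamma'}$. Define
\begin{align*}
\Psi(t,h,u)&=\E\log\sum_\gamma\nu_\gamma\sum_{\bx\in\Sigma_{K_*}}e^{H_t(\bx)+\bsg\cdot\by_h(\gamma)+\cX_u(\bx)}-\tfrac12NR_{11}h_k,\\
\Theta(t,h,u)&=\frac\Psi N+\frac12\int hq-t(V_f(q)+\eps)-\frac{4s_N^2}N\sum_d2^{-d}(u_d-1)^2 .
\end{align*}
Gaussian integration by parts and the Poisson derivative give, with a new pattern $(w,S)$,
\begin{equation}\label{eq:der}
\partial_{h_j}\Psi=-\tfrac N2\E\la R_{12}\one\{\gamma^1\wedge\gamma^2=j\}\ra,\qquad\partial_t\Psi=N\E\log\la e^{f(w,S)}\ra .
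\end{equation}

We maximize $\Theta$ over $t\in[0,\alpha]$, $u\in[0,2]^{\mathbb N}$ and $h$. Apply $(\sum_ia_i)^c\le\sum_ia_i^c$, valid for $c\le1$, at each level of the cascade. This gives $\Theta\le C+C\sqrt{h_0}-\frac12\int(R_{11}-q)h$. Since $q_k<1$, the maximum is attained at some $(t_N,h^N,u^N)$ with $h^N$ bounded uniformly in $N$.

We have $0\le\partial_{u_d}\Psi\le4^{1-d}s_N^2$, so $1\le u_d^N\le5/4$. Let $\vartheta$ be $\Psi$ as a function of $u_d$ alone. Maximality gives, at $u=u_d^N$,
\[
\vartheta(u+y)-\vartheta(u)-y\vartheta'(u)\le4s_N^2y^2\qquad(|y|\le3/4).
\]
By convexity, $\vartheta''(u)\le8s_N^2$ and $\vartheta'(u+y)-\vartheta'(u-y)\le Cs_N^2y$ for small $y$. Taking $y=N^{-1/12}$ in (T4) gives $\E\la|X_d-\E\la X_d\ra|\ra=O(N^{1/4})$. So (T2) applies at the maximizer.

Suppose $t_N>0$ along a subsequence, and pass to a limit of the overlap array, with quantile function $q^*$. Since $\partial_t\Theta\ge0$, \eqref{eq:der} and (T1)--(T3) give $V_f(q^*)\ge V_f(q)+\eps$. On the other hand, raising $h_j,\dots,h_k$ together cannot increase $\Theta$. Hence
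\[
\int_{\zeta_j}^1q\le\E\la R_{12}\one\{\gamma^1\wedge\gamma^2\ge j\}\ra\le\int_{\zeta_j}^1q^*+o(1).
\]
The second inequality holds because the event has probability $1-\zeta_j$. The function $u\mapsto\int_u^1q^*$ is concave and $u\mapsto\int_u^1q$ is affine between grid points, so $\int_u^1q\le\int_u^1q^*$ for all $u$. Lemma~\ref{lem:order}(b) gives $V_f(q^*)\le V_f(q)$, a contradiction.

Thus $t_N=0$ for large $N$. At $t=0$, insert the factor $e^{b(h^N)T}=e^{O(1)}$ and sum over the whole cube. By (T1), $\Psi(0,h^N,u^N)\le N\ell(h^N)+o(N)$, so $\max\Theta\le\cS(q)+o(1)$. Evaluating $\Theta$ at $(\alpha,0,\one)$ gives $\limsup\frac1N\E\log Z^f\le\cS(q)+\alpha(V_f(q)+\eps)$. The upper bound follows.

\subsection{The lower bound}
\paragraph{Step 1: an exact penalty.} On the whole cube consider
\[
\mathcal H_N=H+u_0T-\Pi_N(T)+\cX_u,\qquad\Pi_N(T)=L\sqrt{T^2+N^{7/4}},
\]
with $u_0,u_1,\ldots\in[1,2]$. Let $\Psi_N(u)=\E\log\sum_{\bx}e^{\mathcal H_N}$. Fix $L$ large compared with the constant in Lemma~\ref{lem:slice}. That lemma then shows, uniformly in $u$, that
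\begin{equation}\label{eq:pen}
\Psi_N(u)=\E\log Z^f+o(N),\qquad\E\la|T|\ra=o(N).
\end{equation}
In particular $R_{11}\to1$.

\paragraph{Step 2: adding a spin.} The system of size $N+1$ has a new spin $\sigma_0$, new entries $g_{a0}$, and a Poisson$(\alpha)$ number of new patterns. We may replace its perturbation by that of size $N$. Indeed the covariances differ by $O(s_N^2/N)$, so by Gaussian interpolation $\Psi_{N+1}$ and bounded replica averages change by $o(1)$.

Each old $S_a$ becomes $(\sqrt N S_a+g_{a0}\sigma_0)/\sqrt{N+1}$. Write $f'_a=f'(w_a,S_a)$, and similarly $f_a''$. Taylor's formula gives $\mathcal H_{N+1}-\mathcal H_N=\mathcal W+\mathcal E$, where
\begin{gather*}
\mathcal W=\sigma_0(\Xi+b_N)+\tfrac12\sigma_0^2B-\tfrac12\tilde B+\sum_{a\text{ new}}f(w_a,S_a),\\
\Xi=\frac1{\sqrt N}\sum_{a\le M}f'_ag_{a0},\quad B=\frac1N\sum_{a\le M}f''_a,\quad\tilde B=\frac1N\sum_{a\le M}S_af'_a,\quad b_N=u_0-\Pi_N'(T).
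\end{gather*}
The error $\mathcal E$ consists of $\frac{\sigma_0^2}{2N}\sum_af_a''(g_{a0}^2-1)$, higher Taylor terms, and $O(N^{-1/8})$ from the penalty. The new variables are independent of the Gibbs measure $\la\cdot\ra$ of size $N$. Hence $\E\la\mathcal E^2\ra\to0$, and all fixed exponential moments of $\mathcal W$ and $\mathcal E$ are bounded for large $N$. By H\"older's inequality we can drop $\mathcal E$, both in bounded replica averages and in the increment:
\begin{equation}\label{eq:inc}
\Psi_{N+1}(u)-\Psi_N(u)=\E\log\Big\la\sum_{\sigma_0}e^{\mathcal W}\Big\ra+o(1).
\end{equation}
These increments are uniformly bounded. The field $\Xi$ has covariance $A_{ll'}=\frac1N\sum_af'_a(\bx^l)f'_a(\bx^{l'})$, which is bounded on an overwhelming event.

Now average (T4) over independent uniform $u_d\in[1,2]$. For $d\ge1$ we have $|\vartheta'|\le Cs_N^2$, and $y=N^{-1/12}$ shows that $X_d$ has fluctuations $O(N^{1/4})$ on average. For $d=0$ we have $|\vartheta'|\le CN$, and $y=N^{-1/4}$ shows that $T$ has fluctuations $O(N^{3/4})$ on average. Since $|\Pi_N''|\le LN^{-7/8}$, the bounded observable $b_N$ concentrates.

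By \eqref{eq:pen}, telescoping and Markov's inequality, we can choose a subsequence and parameters $u=u^N$ with the following properties:
\begin{itemize}
\item the increments \eqref{eq:inc} converge to some $\mathcal A\le\liminf\frac1N\E\log Z^f$;
\item $b_N$ converges in probability to a constant $b_*$;
\item (T2) applies, and the overlap array converges, with quantile function $q$.
\end{itemize}
Fix paths $q^k\le1$ that converge uniformly to $q$.

\paragraph{Step 3: the cavity field.} Let $a^k=\alpha\E_w\Gamma_w^k$, where $\Gamma_w^k$ is the function $\Gamma$ for $(f(w,\cdot),1;q^k)$. These functions are nondecreasing and uniformly Lipschitz. Along a subsequence they converge uniformly on $[0,1]$ to a function $a$.

Expand $\E\la(A_{12}-a(R_{12}))^2\ra$. By the Mecke formula for Poisson processes, a sum over one pattern becomes $\alpha N$ times an average with one added pattern. A sum over two distinct patterns becomes $(\alpha N)^2$ times an average with two added patterns. The diagonal terms are $O(1/N)$. By (T2) and (T3), the limits can be computed on the cascades of $q^k$.

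There (T1) says that the added patterns are independent given $\gamma^1\wedge\gamma^2=j$. Each contributes $\E_w\Gamma^k_w(q^k_j)$, because $\Phi_y(s,Y_s)$ is a martingale ending at $f'(Y_1)$. Therefore
\[
\lim_N\E\la(A_{12}-a(R_{12}))^2\ra=\lim_k\int_0^1(a^k-a)(q^k(u))^2\,du=0 .
\]
The same computation with one replica shows that $A_{11}\to a(1)$, and that $B$ and $\tilde B$ converge to constants $B_*$ and $\tilde B_*$, after a further extraction. Integration by parts in $\bg_a$ gives $\E\la\tilde B\ra=\E\la R_{11}(B+A_{11})-R_{12}A_{12}\ra$. Hence $\tilde B_*=B_*+a(1)-\int q\,a(q)$.

Put $h^k=a\circ q^k$, $D=a(1)$ and $b=b_*+c_mB_*/2$. Insert these limits into \eqref{eq:inc} and use $\sigma_0^2=1+c_m\sigma_0$. By (T1)--(T3),
\begin{equation}\label{eq:A}
\mathcal A=\lim_k\Big\{\cF(\theta_b,D;h^k)-\frac D2+\frac12\int h^kq^k+\alpha V_f(q^k)\Big\}.
\end{equation}

\paragraph{Step 4: self-consistency.} The spins of the system of size $N+1$ are exchangeable. With \eqref{eq:pen}, this gives in that system, for every continuous function $F$,
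\[
\E\la\sigma_0\ra\to0,\qquad\E\la(\sigma_0^1\sigma_0^2-R_{12})F(R_{12})\ra\to0 .
\]
We evaluate both limits on the cascades. The first says that $\partial_b\cF(\theta_b,D;h^k)\to0$. By the uniform strict convexity in $b$, we get $b(h^k)\to b$.

For the second, let $\hat\Gamma^k$ be the function $\Gamma$ for $(\theta_b,D;h^k)$, and let $\hat\Gamma$ be a subsequential uniform limit. We obtain $\int(\hat\Gamma(a(q))-q)F(q)=0$. Choosing $F=\hat\Gamma\circ a-{\rm id}$ gives $\hat\Gamma(a(q))=q$.

By (T1), $\hat\Gamma^k(h^k_j)$ is the mean of $\sigma_0^1\sigma_0^2$ given $\gamma^1\wedge\gamma^2=j$, an event whose probability does not depend on $b$. So its derivative in $b$ is uniformly bounded. It follows that $\tilde q^k:=\sq_{h^k}$ converges uniformly to $q$. Now \eqref{eq:A}, Lemma~\ref{lem:order}(a) and Lemma~\ref{lem:concave} give
\[
\mathcal A=\lim_k\{\cS(\tilde q^k)+\alpha V_f(\tilde q^k)\}\ge\cP_f .
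\]
Together with the upper bound, this proves the first claim of Proposition~\ref{prop:soft}. It also shows that $(\tilde q^k)$ is a minimizing sequence.

For the second claim, choose $\rho'\in(\rho,1/2)$ with $\Ent(\rho')<\cP_f$. If $f\le0$, then with high probability $\max\mathcal H_N\le o(N)$, so every point has Gibbs mass at most $e^{-N\cP_f+o(N)}$. A Hamming ball of radius $\rho'N$ has at most $e^{N\Ent(\rho')}$ points, so its mass vanishes. Two replicas are at distance $(2r(1-r)(1-R_{12})+o(1))N$. Hence $q\le1-\rho'/(2r(1-r))$, and the paths $\tilde q^k$ eventually satisfy the stated bound. \qed

\section{From soft to hard constraints}\label{sec:hard}
Fix $\tau>0$. Let $\omega:\R\to[0,1]$ be smooth, even and nondecreasing on $[0,\infty)$. Let it vanish exactly on $[-\kappa,\kappa]$ and equal $1$ on $[\kappa+\tau,\infty)$. Put
\[
f_\beta(w,y)=-\beta\,\omega(mw+\sqrt{1-m^2}\,y),\qquad\by(\bx)=m\bw+\bG(\bx-m\one)/\sqrt N,
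\]
so that $H=-\beta\sum_a\omega(y_a(\bx))$. By monotone convergence $V_{f_\beta}(q)\downarrow V_\kappa(q)$ as $\beta\to\infty$. Exchanging two infima gives
\begin{equation}\label{eq:beta}
\cP_{f_\beta}\downarrow\cP .
\end{equation}

\subsection{Continuity of the formula}
\begin{lemma}\label{lem:V}
For a path $q<1$, the function $\kappa\mapsto V_\kappa(q)$ is concave, and $-I/(1-\bar q)\le V_\kappa(q)\le0$.
\end{lemma}
\begin{proof}
The hard potential is jointly concave in $(y,\kappa)$. Pr\'ekopa's theorem says that marginals of log-concave functions are log-concave \cite{Pre}. So each step of \eqref{eq:rec} preserves joint concavity.

Let $\chi=1-\bar q$. The path $\one_{[\chi,1)}$ has tail integrals at least those of $q$. By Lemma~\ref{lem:order}(b),
\[
V_{f_\beta}(q)\ge\chi^{-1}\E_w\log\E_ze^{\chi f_\beta(w,z)}\ge-I/\chi.
\]
Now let $\beta\to\infty$.
\end{proof}

\begin{lemma}\label{lem:cont}
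If $\cP(\alpha,\kappa)>0$, then $\liminf\cP(\alpha',\kappa')\ge\cP(\alpha,\kappa)$ as $\alpha'\downarrow\alpha$ and $\kappa'\uparrow\kappa$.
\end{lemma}
\begin{proof}
Write $\cP=\cP(\alpha,\kappa)$ and take $0<\eps<\cP/2$. Choose $\rho\in(0,1/2]$ with $\Ent(\rho)<\cP/2$, and put $c=\rho/(2r(1-r))$. By Lemma~\ref{lem:V}, for $\kappa/2\le\kappa'\le\kappa$,
\[
V_{\kappa'}\ge V_\kappa+2(1-\kappa'/\kappa)V_{\kappa/2},
\]
and $V_\kappa$ and $V_{\kappa/2}$ are bounded on $\{q\le1-c\}$. So $\alpha'V_{\kappa'}\ge\alpha V_\kappa-\eps$ on that set when $(\alpha',\kappa')$ is close to $(\alpha,\kappa)$.

Let $P(\beta)$ be the value $\cP_{f_\beta}$ at the parameters $(\alpha',\kappa')$. If $P(\beta)\ge\cP/2$, Proposition~\ref{prop:soft} restricts its infimum to $q\le1-c$. Since $V_{f_\beta}\ge V_{\kappa'}$, we then have $P(\beta)\ge\cP-\eps$. Thus $P$ never takes a value in $[\cP/2,\cP-\eps)$. But $P$ is Lipschitz in $\beta$, and $P(0)=\Ent(r)\ge\cP$. So $P(\beta)\ge\cP-\eps$ for all $\beta$, and \eqref{eq:beta} concludes the proof.
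\end{proof}

\subsection{Approximate solutions and their repair}
\begin{lemma}\label{lem:approx}
Let $M/N\to\alpha$, $0<\mu<\cP(\alpha,\kappa)$ and $\tau,\eps>0$. Let $d(\bx)$ be the Euclidean distance from $\by(\bx)$ to $[-\kappa-\tau,\kappa+\tau]^M$. Overwhelmingly, at least $e^{N\mu}$ points of $\Sigma_{K_*}$ have $d(\bx)\le\eps\sqrt N$.
\end{lemma}
\begin{proof}
Let $\la\cdot\ra$ be the Gibbs measure of $f_\beta$ on $\Sigma_{K_*}$. Its entropy equals $\log Z^{f_\beta}+\beta\la\sum_a\omega(y_a)\ra$ and is at most $N\log2$. Since $\cP_{f_\beta}>0$, we get $\E\la\sum_a\omega(y_a)\ra\le N(\log2)/\beta$ for large $N$. For any $\Lambda$,
\[
d^2\le\Lambda^2\sum_a\omega(y_a)+\sum_ay_a^2\one\{|y_a|>\Lambda\}.
\]
The weight $e^{-\beta\omega(y_a)}$ decreases with $|y_a|$. By Chebyshev's association inequality, removing it can only increase $\la y_a^2\one\{|y_a|>\Lambda\}\ra$. Once it is removed, $(w_a,\bg_a)$ is independent of the Gibbs measure and $y_a$ has Gaussian tails. Letting $\beta\to\infty$ and then $\Lambda\to\infty$ gives $\lim_\beta\limsup_N\E\la d^2\ra/N=0$.

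Put $\lambda=(\log2)/\eps$ and $\hat Z=\sum_{\bx\in\Sigma_{K_*}}e^{-\lambda\sqrt Nd(\bx)}$. The Gibbs variational principle gives $\log\hat Z\ge\log Z^{f_\beta}-\lambda\sqrt N\la d\ra$. Hence $\liminf\frac1N\E\log\hat Z\ge\cP$.

The function $\log\hat Z$ is $C\lambda\sqrt N$-Lipschitz in $(\bw,\bG)$. This pair has the law of a Gaussian conditioned on a convex set, so it satisfies Gaussian concentration. Thus $\hat Z\ge e^{N\mu}+1$ overwhelmingly. The points with $d>\eps\sqrt N$ contribute at most $1$ to $\hat Z$, and each other point contributes at most $1$.
\end{proof}

\begin{lemma}[Repair]\label{lem:repair}
Fix $\alpha,\tau>0$, and let $\eta>0$ be small enough. Let $\bB$ be an $M\times n$ standard Gaussian matrix, with $M\le\alpha N$ and $n=\lfloor\eta N\rfloor$. Overwhelmingly, for every $u\in\R^M$ with $\|u\|_2\le\eta^2\sqrt N$ there is $s\in\{-1,1\}^n$ with $\|\bB s/\sqrt N-u\|_\infty\le\tau$.
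\end{lemma}
\begin{proof}
\emph{A fractional solution.} Suppose no $s\in[-1,1]^n$ has error at most $\tau/2$. By separation, some unit vector $\lambda$ satisfies
\[
\|\bB^\top\lambda\|_1/\sqrt N+\tfrac\tau2\|\lambda\|_1<\lambda\cdot u\le\eta^2\sqrt N.
\]
So $\|\bB^\top\lambda\|_1<\eta^2N$, and $\lambda$ lies in the set $\mathcal K$ of unit vectors with $\|\lambda\|_1\le2\eta^2\sqrt N/\tau$. Splitting Gaussian coordinates at height $\eta^{-1/2}$, the Gaussian width of $\mathcal K$ is at most
\[
2\eta^{3/2}\sqrt N/\tau+\big(M\,\E(|z|-\eta^{-1/2})_+^2\big)^{1/2}\le\eta\sqrt N .
\]
Gordon's inequality \cite{Gor} gives $\E\min_{\mathcal K}\|\bB^\top\lambda\|_1\ge\sqrt{2/\pi}\,n-\sqrt n\cdot\text{width}\ge2n/3$. The minimum is $\sqrt n$-Lipschitz in $\bB$, so overwhelmingly it exceeds $n/2>\eta^2N$. On this event a fractional solution exists for every $u$.

\emph{Rounding.} We use the partial colouring theorem of Lovett and Meka \cite{LM}, with its accuracy parameter sent to zero. Let $v_a\in\R^k$, $s\in[-1,1]^k$ and $t>0$ satisfy $\sum_a\exp(-t^2/(16\|v_a\|_2^2))\le k/16$. Then some $s'\in[-1,1]^k$ has at least $k/2$ coordinates equal to $\pm1$ and satisfies $\max_a|v_a\cdot(s'-s)|\le t$.

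For $1\le k\le n$ let $\Lambda_k=8\log(N/k)$ and $e_{a,k}=\sum_i(B_{ai}^2-\Lambda_k)_+$. Since $\E e^{(z^2-\Lambda)_+/4}\le1+\sqrt2e^{-\Lambda/4}$, we have $\E\exp(\frac14\sum_ae_{a,k})\le e^{k^2}$ for small $\eta$. So, with probability at least $1-ne^{-\eta N}$,
\[
\sum_ae_{a,k}\le4(k^2+\eta N)\quad\text{for all }k.
\]
Let $v_a$ be row $a$ of $\bB$ restricted to any $k$ columns. Then $\|v_a\|_2^2\le2\max\{k\Lambda_k,e_{a,k}\}$. Take $t_k=64(\sqrt k\log(N/k)+\sqrt{\eta N/k})$. Using $e^{-x}\le1/x$ we get
\[
\sum_ae^{-t_k^2/(16\|v_a\|_2^2)}\le Me^{-t_k^2/(32k\Lambda_k)}+\frac{32}{t_k^2}\sum_ae_{a,k}\le M\Big(\frac kN\Big)^{16}+\frac k{32}\le\frac k{16}.
\]
Apply partial colouring repeatedly to the coordinates that are still fractional. Their number at least halves each time, so each row moves in total by at most $C\sqrt{\eta N}\log(1/\eta)\le\tau\sqrt N/2$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:pl}}
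\emph{Upper bound.} Let $\mu>\cP$. By \eqref{eq:beta}, fix $\beta$ with $\cP_{f_\beta}<\mu$. Work on the event of Lemma~\ref{lem:slice}. The vector in \eqref{eq:Zpl} differs from $\by(\bx)$ by $(m_N-m)(\bw-\bG\one/\sqrt N)$, which has norm $o(\sqrt N)$. So every point counted by $Z_N$ has $H\ge-o(N)$, and
\[
Z_N\le e^{o(N)}Z^{f_\beta}_{Nr_N}\le e^{o(N)}Z^{f_\beta}.
\]
One pattern changes $\log Z^{f_\beta}$ by at most $\beta$. Proposition~\ref{prop:soft} and the bounded differences inequality finish the proof.

\emph{Lower bound.} Let $0<\mu<\cP$. By Lemma~\ref{lem:cont}, fix a small $\tau$ and then a small $\eta$ such that, with $\eta'=\eta/(r(1-r))$,
\[
(1-\eta')\,\cP\big(\alpha/(1-\eta'),\,\kappa-5\tau\big)>\mu .
\]
Apply Lemma~\ref{lem:approx} to the first $N'=\lfloor(1-\eta')N\rfloor$ coordinates. Overwhelmingly there are $e^{N\mu}$ vectors $\bx'$ with $\lfloor rN'\rfloor$ minus signs such that $\by(\bx')$, defined with $N'$ in place of $N$, is within $\eta^2\sqrt N/2$ of $[-\kappa+4\tau,\kappa-4\tau]^M$.

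To reach $\Sigma_{Nr_N}$, the other coordinates must contain $(r\eta'+o(1))N$ minus signs and $((1-r)\eta'+o(1))N$ plus signs. Both numbers exceed $n=\lfloor\eta N\rfloor$. So we can reserve $n$ pairs of coordinates, give pair $i$ the values $(s_i,-s_i)$, and fix the remaining signs in advance. With $\varrho=\sqrt{N'/N}$, the vector in \eqref{eq:Zpl} equals
\[
\varrho\,\by(\bx')+(m_N-\varrho m)\bw+\bG\xi/\sqrt N+\sqrt2\,\bB s/\sqrt N .
\]
Here $\bB$ is standard Gaussian, with columns the normalized differences of the paired columns. The vector $\xi$ is deterministic and $\|\xi\|_2^2\le5\eta'N$.

For small $\eta$, the second term lies in $[-\tau,\tau]^M$. The third has independent Gaussian entries of variance at most $5\eta'$. Its mean distance to $[-\tau,\tau]^M$ is at most $Ce^{-\tau^2/(20\eta')}\sqrt N$, so overwhelmingly the distance is at most $\eta^2\sqrt N/2$. The first three terms therefore sum to a point of $[-\kappa+2\tau,\kappa-2\tau]^M$ plus a vector $u$ with $\|u\|_2\le\eta^2\sqrt N$.

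Lemma~\ref{lem:repair}, applied to $-u/\sqrt2$, gives signs $s$ that cancel $u$ up to $\sqrt2\tau$ in each coordinate. That lemma holds for all $u$ at once. So every one of the vectors $\bx'$ extends to a point counted by $Z_N$. \qed

\section{Analysing the local entropy and its thresholds}\label{sec:an}
\subsection{Comparison with the annealed entropy}
\begin{proof}[Proof of Theorem~\ref{thm:small}(a) and (b)]
The path $q=0$ gives $\cP\le\phi_1$. For a general path put $\chi=1-\bar q$, and write $\Ent=\Ent(r)$. We test $\cS(q)$ with constant paths $h$ in two ways.

First, let $\sigma(z)=\sigma_-$ for $z\le z_r$ and $\sigma(z)=\sigma_+$ otherwise. This spin has mean zero, so for every $b$,
\[
\E\theta_b(\sqrt h\,z)\ge\sqrt h\,\E[z\sigma(z)]=\sqrt{2Jh}.
\]
Optimizing $\sqrt{2Jh}-\chi h/2$ gives $\cS(q)\ge J/\chi$. In particular $J\le\cS(0)=\Ent$. Second, \eqref{eq:grad} and \eqref{eq:spin} give $\ell(h)\ge\Ent-h^2/(4(1-m^2))$. Optimizing again gives $\cS(q)\ge\Ent+r(1-r)\bar q^2$. With Lemma~\ref{lem:V},
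\begin{equation}\label{eq:low}
\cS(q)+\alpha V_\kappa(q)\ge\max\big\{J/\chi,\ \Ent+r(1-r)\bar q^2\big\}-\eps/\chi .
\end{equation}
Suppose $\eps\le J$. Use the first bound for $\chi\le J/\Ent$ and the second otherwise. In both cases \eqref{eq:low} is at least $\Ent(1-\eps/J)$, which proves (a).

Let $e=(\phi_1)_+-\cP_+$. Whether or not $\eps\le J$, it follows that
\begin{equation}\label{eq:e}
0\le e\le\eps(\Ent/J-1).
\end{equation}
Suppose $\eps\le J/2$, and put $\chi_0=J/(2\Ent)$, which is bounded below by an absolute constant. For $\chi\le\chi_0$, the right side of \eqref{eq:low} is at least $\Ent$. For $\chi\ge\chi_0$ it is at least
\[
\phi_1+r(1-r)\bar q^2-\frac{\eps\bar q}{\chi_0}\ge\phi_1-\frac{\eps^2}{4\chi_0^2r(1-r)}.
\]
So $e\le C\eps^2/(r(1-r))$. If $\eps>J/2$, the same bound follows from \eqref{eq:e}, since $J\ge c\,r(1-r)$. The second bound in (b) follows from the first when $r(1-r)\ge\sqrt\eps$, and from \eqref{eq:J} and \eqref{eq:e} otherwise.
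\end{proof}

\subsection{Replica symmetry}
\begin{proof}[Proof of Theorem~\ref{thm:small}(c)]
Let $c=\rho/(2r(1-r))$, so that $\alpha/c^2=1-m^2$. Since $\cP_{f_\beta}\ge\cP>\Ent(\rho)$, Proposition~\ref{prop:soft} and \eqref{eq:beta} restrict \eqref{eq:P} to $q\le1-c$. Fix such a path.

Approximate the hard potential from above by smooth concave potentials that are affine near $\pm\infty$. For these, $\Phi_{yy}\le0$ by Pr\'ekopa's theorem. Since $\zeta=1$ on $[1-c,1]$, the function $\Phi(1-c,\cdot)$ is the logarithm of a convolution with a Gaussian of variance $c$. Hence $\Phi_{yy}(1-c,\cdot)\ge-1/c$. By \eqref{eq:second} this bound holds at earlier times too. Lemma~\ref{lem:order}(c) with $\Lambda=c^{-2}$ gives, in the limit,
\[
\alpha V_\kappa(q)\ge\alpha V_\kappa(\bar q)-\tfrac14(1-m^2)\Var(q).
\]
The function $\ell(h)+h\bar q/2$ of a constant $h\ge0$ tends to $-\infty$, so it has a maximizer $\bar h$, and $\sq_{\bar h}=\bar q$. By Lemma~\ref{lem:concave} the maximum is $\cS(\bar q)$. By \eqref{eq:spin}, $\bar h\ge(1-m^2)\bar q$, so $h=\bar h+(1-m^2)(q-\bar q)$ is a path. Lemma~\ref{lem:order}(c) for $\ell$, with $\Lambda=1/(1-m^2)$, gives
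\[
\cS(q)\ge\ell(h)+\tfrac12\int hq\ge\cS(\bar q)+\tfrac14(1-m^2)\Var(q).
\]
Adding the two inequalities shows that the constant path $\bar q$ does at least as well as $q$.
\end{proof}

\subsection{Energetic and entropic thresholds}
\begin{proof}[Proof of Corollary~\ref{cor:thr}]
At $r=\tilde r\upsilon/4$ we have $\Ent(r)/\alpha\to\tilde r/4$ and $(1-m^2)/\upsilon\to\tilde r$. Also $w/\sqrt\upsilon$ is bounded and converges in law to $\tilde\kappa_0U$. So $I$ converges and $\phi_1/\alpha\to\tilde\phi(\tilde r)$, locally uniformly in $\tilde r>0$. Theorem~\ref{thm:small}(b) gives the first claim.

Now let $\tilde\kappa_0=0$, so that $\tilde\phi(\tilde r)=\tilde r/4-E(\tilde r/\tilde\kappa^2)$. This function starts at $0$, is positive for small $\tilde r$, and tends to infinity. If $\tilde\kappa>\kentr$, its derivative is positive. If $\tilde\kappa<\kentr$, its derivative is negative somewhere, so $\tilde\phi_+$ is not monotone. This proves (b). If $\tilde\kappa<\kener$, then $\tilde\phi<0$ on an interval, and we use $\cP\le\phi_1$.

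Finally let $\tilde\kappa>\kener$. By Theorem~\ref{thm:small}(a) and symmetry, it suffices to show $\alpha I<J$ for all $r\le1/2$. Put $s=4r(1-r)/(\kappa-\kappa_0)^2$. Since $|mw|\le\kappa_0$, we have $I\le E(s)$. Therefore, uniformly in $r$,
\[
\frac{\alpha I}{r(1-r)}\le(1+o(1))\,\frac{4E(s)}{\tilde\kappa^2s}\,\log\frac1\alpha .
\]
Fix $t>0$ with $\kener^2/\tilde\kappa^2<1-t$. If $r\le\alpha^{1-t}$, the right side is at most $(\kener^2/\tilde\kappa^2+o(1))\log(1/\alpha)$, while \eqref{eq:J} gives $J/(r(1-r))\ge(1-t-o(1))\log(1/\alpha)$. If $r>\alpha^{1-t}$, then $s\ge\alpha^{-t}$ and $E(s)=O(\log s)$. The right side then tends to $0$, while $J/(r(1-r))$ is bounded below.
\end{proof}

\section{Conclusion and discussion}\label{sec:con}
Formula \eqref{eq:P} gives the local entropy of the SBP for all densities, all distances and all satisfiable reference margins. The concentration assumption of \cite{BEKZ} is bypassed: Theorem~\ref{thm:pl} supplies the concentration needed for this model, and we do not prove the assumption for general intervals.

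Two finer questions remain open. First, we do not know whether a constant path is optimal whenever $\cP>0$. Theorem~\ref{thm:small}(c) does not reach the window $r\asymp\alpha/\log(1/\alpha)$, where we obtain the value up to $o(\alpha)$. Second, above $\kentr$ we prove monotonicity only for the limiting profile, which leaves room for oscillations of lower order at a fixed $\alpha$. Our results also say nothing about whether efficient algorithms can find these solutions.

\begin{thebibliography}{99}\small
\bibitem{ALS} E.~Abbe, S.~Li, A.~Sly, Proof of the contiguity conjecture and lognormal limit for the symmetric perceptron, FOCS 2021.
\bibitem{ALS2} E.~Abbe, S.~Li, A.~Sly, Binary perceptron: efficient algorithms can find solutions in a rare well-connected cluster, STOC 2022.
\bibitem{ASS} M.~Aizenman, R.~Sims, S.~Starr, Extended variational principle for the Sherrington--Kirkpatrick spin-glass model, Phys.\ Rev.\ B 68 (2003).
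\bibitem{Alt} D.~J.~Altschuler, Critical window of the symmetric perceptron, arXiv:2205.02319.
\bibitem{APZ} B.~Aubin, W.~Perkins, L.~Zdeborov\'a, Storage capacity in symmetric binary perceptrons, J.\ Phys.\ A 52 (2019).
\bibitem{BDLZ} C.~Baldassi, R.~Della Vecchia, C.~Lucibello, R.~Zecchina, Clustering of solutions in the symmetric binary perceptron, arXiv:1911.06756.
\bibitem{Bal} C.~Baldassi, A.~Ingrosso, C.~Lucibello, L.~Saglietti, R.~Zecchina, Subdominant dense clusters allow for simple learning and high computational performance in neural networks with discrete synapses, Phys.\ Rev.\ Lett.\ 115 (2015).
\bibitem{BEKZ} D.~Barbier, A.~El Alaoui, F.~Krzakala, L.~Zdeborov\'a, On the atypical solutions of the symmetric binary perceptron, arXiv:2310.02850.
\bibitem{BNSX} E.~Bolthausen, S.~Nakajima, N.~Sun, C.~Xu, Gardner formula for Ising perceptron models at small densities, arXiv:2111.02855.
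\bibitem{BM} J.~Boursier, J.-C.~Mourrat, Free energy of non-convex multi-species Ising spin glasses with external fields, arXiv:2610.18350.
\bibitem{CIM} H.-B.~Chen, V.~Issa, J.-C.~Mourrat, Free energy of non-convex multi-species spin glasses with centered Ising spins, arXiv:2606.16636.
\bibitem{CM} H.-B.~Chen, J.-C.~Mourrat, On Hamilton--Jacobi equations and perceptron models, arXiv:2611.20870.
\bibitem{DS} J.~Ding, N.~Sun, Capacity lower bound for the Ising perceptron, arXiv:1809.07742.
\bibitem{FS} Fu and Sohn, preprint on the Parisi formula for Ising and spherical perceptrons (2026), as described in \cite{CM}.
\bibitem{GKPX} D.~Gamarnik, E.~C.~K{\i}z{\i}lda\u{g}, W.~Perkins, C.~Xu, Algorithms and barriers in the symmetric binary perceptron model, FOCS 2022.
\bibitem{Gor} Y.~Gordon, On Milman's inequality and random subspaces which escape through a mesh in $\R^n$, Lecture Notes in Math.\ 1317 (1988).
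\bibitem{KR} J.~H.~Kim, J.~R.~Roche, Covering cubes by random half cubes, with applications to binary neural networks, J.\ Comput.\ System Sci.\ 56 (1998).
\bibitem{LM} S.~Lovett, R.~Meka, Constructive discrepancy minimization by walking on the edges, SIAM J.\ Comput.\ 44 (2015).
\bibitem{Mou} J.-C.~Mourrat, Nonconvex interactions in mean-field spin glass models, Probab.\ Math.\ Phys.\ 2 (2021).
\bibitem{NS} S.~Nakajima, N.~Sun, Sharp threshold sequence and universality for Ising perceptron models, SODA 2023.
\bibitem{OAI} OpenAI, The free energy of the Ising random perceptron, preprint, github.com/openai/math (September 2026).
\bibitem{Pan} D.~Panchenko, \emph{The Sherrington--Kirkpatrick Model}, Springer, 2013.
\bibitem{PT} D.~Panchenko, M.~Talagrand, On one property of Derrida--Ruelle cascades, C.\ R.\ Math.\ 345 (2007).
\bibitem{PX} W.~Perkins, C.~Xu, Frozen 1-RSB structure of the symmetric Ising perceptron, arXiv:2102.05163.
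\bibitem{Pre} A.~Pr\'ekopa, On logarithmic concave measures and functions, Acta Sci.\ Math.\ (Szeged) 34 (1973).
\bibitem{Tal} M.~Talagrand, \emph{Mean Field Models for Spin Glasses, Volume II}, Springer, 2011.
\end{thebibliography}
\end{document}
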